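\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qe}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\begin{document}
\title[Connected summands of minimal hypersurfaces in $\Sph^4$]{Necks along knots and the connected summands of embedded minimal hypersurfaces in the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed orientable $3$-manifold is a connected summand of a closed embedded minimal hypersurface in the round sphere $\Sph^4$ if and only if it embeds smoothly in $S^4$ after a point is removed. This settles Hsiang's realization problem in $\Sph^4$ at the level of connected summands. In particular, the Poincar\'e sphere, all lens spaces of odd order and infinitely many hyperbolic manifolds occur. We also prove that every closed hypersurface of $S^4$, after connected sum with copies of $S^1\times S^2$ and removal of finitely many points, is diffeomorphic to a complete embedded minimal hypersurface of finite total curvature in $\R^4$. The hypersurfaces consist of nearly parallel sheets joined by catenoidal necks at points and along prescribed links.
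\end{abstract}
\maketitle

\section{Introduction}
Which closed manifolds embed as minimal hypersurfaces in a round sphere? Equivalently, what can the link of a minimal hypercone with an isolated singularity be? In $\Sph^3$ the answer is due to Lawson \cite{La}: every closed surface which embeds smoothly also embeds minimally.

In $\Sph^4$ much less is known. The classical examples are the equator and the Clifford and Cartan hypersurfaces. Equivariant ODE methods give further hyperspheres \cite{Hs83} and hypertori \cite{CS}. Hsiang asked the following.

\begin{qe}[\cite{Hs93}, Problem 3]\label{q}
How can one produce closed embedded minimal hypersurfaces in $\Sph^4$ other than copies of $S^3$, $S^1\times S^2$, $T^3$ and $SO(3)/(\mathbb Z_2\times\mathbb Z_2)$?
\end{qe}

Kapouleas and Zou \cite{KZ} obtained connected sums of copies of $S^1\times S^2$ by doubling the equator. Ko \cite{Ko} obtained such sums by developing the cohomogeneity two min-max theory proposed by Pitts and Rubinstein; see also Wang--Wang--Zhou \cite{WWZ}. Wang \cite{Wa} then realized infinitely many circle bundles and Seifert manifolds. As far as we know, every prime summand of every example in the literature is Seifert fibered. We show that minimality places no restriction at all on the connected summands.

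\subsection{Main Results}
Closed manifolds are assumed connected. A \emph{stabilization} of a closed $3$-manifold is its connected sum with finitely many copies of $S^1\times S^2$.

\begin{thm}\label{main}
Let $Y$ be a closed $3$-manifold which embeds smoothly in $S^4$. Then for some $k\ge1$ a stabilization of $\#^kY$ is diffeomorphic to an embedded minimal hypersurface in $\Sph^4$. There is a sequence of such hypersurfaces with $k\to\infty$ and bounded area.
\end{thm}

\begin{thm}\label{summand}
A closed orientable $3$-manifold $Y$ is a connected summand of a closed embedded minimal hypersurface in $\Sph^4$ if and only if $Y\setminus\{\mathrm{point}\}$ embeds smoothly in $S^4$.
\end{thm}

The condition is clearly necessary. Conversely, if the complement of an open ball in $Y$ embeds, then the boundary of its regular neighborhood is $Y\#(-Y)$, and Theorem \ref{main} applies.

Zeeman \cite{Ze} proved that every cyclic branched cover of a knot in $S^3$ embeds in $S^4$ after puncturing. These covers include the lens spaces of odd order, the Poincar\'e sphere, and infinitely many hyperbolic manifolds. Epstein \cite{Ep} proved that punctured lens spaces of even order do not embed. Hence we obtain the following.

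\begin{cor}
The Poincar\'e sphere and infinitely many closed hyperbolic $3$-manifolds are connected summands of closed embedded minimal hypersurfaces in $\Sph^4$. The lens space $L(p,q)$, $p\ge2$, is such a summand if and only if $p$ is odd.
\end{cor}

Theorem \ref{main} is deduced from a Euclidean statement, in which one copy of $Y$ suffices.

\begin{thm}\label{euclid}
Let $Y$ be a closed $3$-manifold which embeds smoothly in $S^4$. There is a complete embedded minimal hypersurface in $\R^4$ with $\int|A|^3<\infty$ which is diffeomorphic to a stabilization of $Y$ minus finitely many points.
\end{thm}

\subsection{Outline of the proof}
We take horizontal sheets in $\R^3\times\R$ and join sheet $i-1$ to sheet $i$ along a set $K_i\subset\R^3$, called a \emph{level}, which is either finite or a link. We first show that two consecutive links can produce a stabilization of any hypersurface of $S^4$.

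Each neck bends the two sheets that it meets by a Newtonian potential. If $V$ is the gap between two sheets, a small neck at a point is balanced at a critical point of $V$, and a thin neck along a knot is balanced if the knot is critical for $\int V^2d\ell$. So each level can be held in place by the potential of the previous one. Starting from a single catenoid, we show that finitely many levels can generate an essentially arbitrary potential, and that every link is balanced by some potential.

The main analytic step is the neck along a knot. It is modeled on the product of a circle with a two-dimensional catenoid of waist $\tau$. Its Morse index is of order $1/\tau$, so the Jacobi operator is not invertible for all small $\tau$. We truncate high frequencies along the knot and use analyticity to solve the equation up to an error smaller than every power of $\tau$. We then choose the scale so that the inverse of the Jacobi operator is bounded by a power of $1/\tau$.

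The resulting hypersurface of $\R^4$ is nondegenerate. We insert small copies of it between parallel copies of the equator of $\Sph^4$, and hold the sheets apart by catenoids placed on axes of symmetry.

\subsection{Related constructions and further discussion}
Balancing small catenoids between parallel planes goes back to Traizet \cite{Tr}. Hypersurfaces with many planar ends in higher dimensions were glued from catenoids by Fakhi--Pacard \cite{FP}, Coutant \cite{Co} and Aryan--McWeeney \cite{AM}. Such necks only perform connected sums. Our last step uses the ideas of Kapouleas' linearized doubling \cite{Ka,KZ} and Wiygul's stacking \cite{Wi}, together with an electrostatic energy as in Chu--Stern \cite{ChS}. Resonance, and its treatment by accurate approximate solutions and spectral gaps, is familiar from Malchiodi--Montenegro \cite{MM} and Mazzeo--Pacard \cite{MP}. Realizing a link by the Cauchy--Kovalevskaya theorem, nondegeneracy and global approximation is a strategy of Enciso and Peralta-Salas \cite{EP}.

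We do not determine which $3$-manifolds are themselves minimal hypersurfaces of $\Sph^4$. The number $k$ in Theorem \ref{main} is the order of a symmetry group, and we do not know whether one can take $k=1$.

\subsection{Organization}
Section 2 contains the topological reduction, and Section 3 the construction of balanced configurations. Sections 4 and 5 treat necks at points and along knots. We prove Theorem \ref{euclid} in Section 6 and Theorem \ref{main} in Section 7. The Appendix contains an expansion of the potential of a curve.

\section{Topology of stacks}
In this section, we show that our gluing pattern reaches every hypersurface of $S^4$ up to stabilization.

Let $K_1,\dots,K_N\subset\R^3\subset S^3$ be nonempty finite sets or links with $K_i\cap K_{i+1}=\emptyset$. Take copies $S_0,\dots,S_N$ of $S^3$. Remove a thin tubular neighborhood of $K_i$ from $S_{i-1}$ and from $S_i$, and glue the two boundaries by the identity. We call the resulting closed orientable manifold the \emph{stack} $\mathbf S(K_1,\dots,K_N)$. We use two observations.
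\begin{enumerate}
\item[(S1)] If $K_j$ is finite, the stack is a stabilization of the connected sum of $\mathbf S(K_1,\dots,K_{j-1})$ and $\mathbf S(K_{j+1},\dots,K_N)$. The empty stack is $S^3$, and the stack of one unknot is $S^1\times S^2$.
\item[(S2)] If $L$ and $L'$ are disjoint links, each of them trivial, then $\mathbf S(L,L')$ is a stabilization of the $0$-surgery on $L\cup L'$. Indeed, the exterior of a trivial link is a connected sum of solid tori in which the longitudes bound disks.
\end{enumerate}
Surgeries as in (S2) are a standard source of hypersurfaces of $S^4$ \cite{Hi}. We need the following stable converse. A different stable normal form was given by Agol and Freedman \cite{AF}.

\begin{prop}\label{top}
If a closed $3$-manifold $Y$ embeds in $S^4$, then a stabilization of $Y$ is the $0$-surgery on the union of two disjoint nonempty links $L,L'$, each of them trivial.
\end{prop}
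\begin{proof}
Let $Y$ bound a compact region in $\R^4$. Take a handle decomposition of this region without $4$-handles and discard the $3$-handles. This stabilizes the boundary. So, working in the PL category, we may assume that $Y=\partial\mathcal N(P)$, where $\mathcal N$ denotes a regular neighborhood and $P\subset\R^3\times(0,1)$ is a connected $2$-complex. By general position and subdivision, the projection $\pi:P\to\pi(P)\subset\R^3$ is simplicial and injective on each simplex. Let $G$ be the $1$-skeleton of $\pi(P)$ and $G^0$ its vertex set. Let $C$ be a large cube and put
\[
B=C\times[-1,0],\qquad Z=B\cup(G\times[0,1]),\qquad P'=P\cup B\cup(G\times\{1\})\cup(G^0\times[0,1]).
\]
The complex $P'$ is connected and is obtained from $P\sqcup B$ by adding a graph. Hence $\partial\mathcal N(P')$ is a stabilization of $Y$. The complex $Z$ collapses to $B$, so $\mathcal N(Z)$ is a $4$-ball.

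For each edge $e$ of $G$, the edges of $P$ over $e$ cut the wall $e\times[0,1]$ into $2$-cells. We pass from $Z$ to $P'$ by deleting these open cells and adding the triangles of $P$. Therefore $\partial\mathcal N(P')$ is a surgery on a link $L\cup L'$ in $\partial\mathcal N(Z)=S^3$. Here $L$ consists of the meridians of the wall cells and $L'$ of the attaching circles of the triangles. Each framing extends over a disk in a $4$-ball on one side of $S^3$, so all framings are zero.

Join the wall cells to the top edges of their walls by disjoint vertical segments. The part of $\partial\mathcal N(Z)$ over such a segment is a disk bounded by the corresponding meridian. So $L$ is trivial. Over a triangle $\Delta$ of $\pi(P)$, the sphere $\partial\mathcal N(Z)$ contains the disk $(\partial\Delta'\times[\eta,1])\cup(\Delta'\times\{\eta\})$, where $\Delta'\subset\Delta$ is a slightly smaller triangle and $\eta>0$ is small. These disks are disjoint, and their union contains $L'$. So $L'$ is trivial. If either link is empty, we add a split unknot to it.
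\end{proof}

\section{Balanced configurations of points and links}
In this section, we construct the limiting positions of the necks. For a measure $\mu$ on $\R^3$, a positive function $V$ and a link $K$, put
\[
U_\mu(x)=\int\frac{d\mu(y)}{|x-y|},\qquad \mathcal L_V(K)=\int_KV^2\,d\ell .
\]
The link is critical for $\mathcal L_V$ when its curvature vector $\kappa$ satisfies $V\kappa=2\nabla^\perp V$.

\subsection{Towers}
The first two levels are always the same. Let $K_1=\{0\}$, $q_1=1$ and $\mu_1=\delta_0$. Let $K_2$ be the unit circle in $\{x_3=0\}$, and put $c_2=1$, $V_2=c_2+U_{\mu_1}$ and $\mu_2=\frac12V_2\,d\ell|_{K_2}$. With $r=\log|x|$ we have $V_2^4dx^2=(2+2\cosh r)^2(dr^2+g_{\Sph^2})$. So $K_2$ is critical for $\mathcal L_{V_2}$, with second variation $4\int(r'^2+\frac12r^2+\vartheta'^2-\vartheta^2)$, where $\vartheta$ is the latitude. Its kernel is two-dimensional and comes from rotations.

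A \emph{tower} consists of these two levels together with finite sets $K_3,\dots,K_J$ and numbers $q_i>0$, subject to two conditions. Consecutive levels are disjoint. With $\mu_i=q_i\sum_{x\in K_i}\delta_x$, the points form a critical point of
\[
\mathcal W=\sum_{i=3}^J\Big(\int U_{\mu_{i-1}}d\mu_i-q_i^2\sum_{x\ne x'\in K_i}\frac1{|x-x'|}\Big),
\]
where the inner sum is over ordered pairs. The function $\mathcal W$ is invariant under the group $SO(2)$ of rotations about the $x_3$-axis. The tower is \emph{nondegenerate} if the kernel of $D^2\mathcal W$ is the tangent space of the orbit.

We call a critical point of a harmonic function \emph{good} if it is nondegenerate and the lowest eigenvalue of the Hessian is simple. This is an open condition. We have
\begin{equation}\label{hess}
D^2\sum_j\frac{w_j}{|x-z_j|}=\sum_j\frac{w_j}{|x-z_j|^3}(3n_j\otimes n_j-I),\qquad n_j=\frac{x-z_j}{|x-z_j|}.
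\end{equation}
So if positive charges are coplanar but not collinear, every nondegenerate critical point of their potential is good, and its lowest eigenvector is normal to the plane.

\begin{lem}[Adding a level]\label{add}
Consider a nondegenerate tower with $J\ge2$. Let $z_1,\dots,z_l$ be distinct nondegenerate critical points of $U_{\mu_J}$, and let $k_j\ge1$, with $k_j=1$ unless $z_j$ is good. For small $\delta>0$ there is a nondegenerate tower with $J+1$ levels, whose first $J$ levels converge to the given ones as $\delta\to0$, and with
\[
K_{J+1}=\bigcup_j\big(z_j+\delta(X_j+o(1))\big).
\]
Here $X_j$ consists of $k_j$ points on a line spanned by a lowest eigenvector at $z_j$. If the given tower is $SO(2)$-invariant, we may also allow $k_j>1$ at one point of the axis where the Hessian is a positive multiple of $\diag(-1,-1,2)$.
\end{lem}
\begin{proof}
Let $S$ be the Hessian at $z_j$, with eigenvalues $-s_1\le s_2\le s_3$. Since $S$ is traceless, $s_1>0$. Put $E_j=\frac12\sum_aS(x_a,x_a)-\sum_{a\ne b}|x_a-x_b|^{-1}$. On ordered $k_j$-tuples on the first eigenline, $E_j$ is strictly concave and has a maximum $X_j=(x_a)$. The critical point equation is $\mathsf Bx=s_1x$, where
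\[
(\mathsf By)_a=\sum_{b\ne a}w_{ab}(y_a-y_b),\qquad w_{ab}=2|x_a-x_b|^{-3}.
\]
The Hessians of $E_j$ in the two transverse directions are $s_2+\mathsf B$ and $s_3+\mathsf B$.

We now use an argument of Conley (see \cite{Pa}). The operator $\mathsf B$ acts on the differences $y_{c+1}-y_c$ by a matrix whose $(a,c)$ entry is $\sum_{b\le c}(w_{a+1,b}-w_{ab})$ for $c<a$ and $\sum_{b>c}(w_{ab}-w_{a+1,b})$ for $c>a$. These entries are negative, and the differences of $x$ form a positive eigenvector. By the Perron--Frobenius theorem, the two lowest eigenvalues of $\mathsf B$ are $0$ and $s_1$, and both are simple. So $X_j$ is a nondegenerate critical point of $E_j$. In the last case of the lemma, it is nondegenerate modulo $SO(2)$.

Take $q_{J+1}=\delta^3$. Write the new points as $z_j+\delta x_a$ and displace the old points by $\delta^2\eta$. After division by powers of $\delta$, the critical point equations become $D^2\mathcal W\,\eta=O(\delta)$ and $\nabla E_j=O(\delta)$. We conclude by the implicit function theorem, on a slice to the $SO(2)$-orbit if the orbit is not a point.
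\end{proof}

By uniqueness in this proof, if the old finite levels and the sets $z_j+X_j$ lie on the axis, or in the plane $\{x_2=0\}$, then so do the new finite levels.

\subsection{Prescribing the last level}
A \emph{$k$-string at $z$} is a sequence of $k$-point sets which converges to $z$ and, after translations and dilations, converges to $k$ distinct collinear points. A finite set $Z$ is \emph{accessible} if the following holds for all $\eta>0$ and all positive integers $(k_z)_{z\in Z}$. There are points $z'$ with $|z'-z|<\eta$, and a sequence of nondegenerate towers, not $SO(2)$-invariant, whose last levels are unions of $k_z$-strings at the points $z'$.

By \eqref{hess}, collinear positive charges have a nondegenerate critical point between any two consecutive ones. After rescaling, the same holds inside each string of such a sequence. So Lemma \ref{add} lets us pass every string to a new level with any smaller number of points. If we start with long strings whose lengths are nearly proportional to given weights, we obtain two rules.
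\begin{enumerate}
\item[(A1)] Nonempty subsets of accessible sets are accessible.
\item[(A2)] If $Z$ is accessible and $x$ is a good critical point of $\sum_{z\in Z}w_z|\cdot-z|^{-1}$ for some $w_z>0$, then $Z\cup\{x\}$ is accessible.
\end{enumerate}

\begin{lem}\label{access}
There is an open ball $\mathcal O\subset\R^3$ all of whose finite subsets are accessible.
\end{lem}
\begin{proof}
We first find four affinely independent points forming an accessible set. We apply Lemma \ref{add} repeatedly, each time with $\delta$ small depending on the earlier choices.

The Hessian of $U_{\mu_2}$ at the origin is a positive multiple of $\diag(1,1,-2)$. Let $K_3$ consist of three points of the axis near the origin. There are two critical points between them. Let $K_4$ consist of one point at the first, and of three points in the $x_1$-direction at the second. Then $K_4$ spans the plane $\{x_2=0\}$. Its potential has a good critical point $p_1$ between the single point and the triple, and two more, $p_2$ and $p_3$, inside the triple. The segment $p_2p_3$ is much shorter than $p_1p_3$ and nearly perpendicular to it.

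Let $K_5$ consist of one point at $p_1$, one at $p_2$, and three in the $x_2$-direction at $p_3$. The potential of the charges $1,1,3$ at $p_1,p_2,p_3$ has good critical points near interior points of $p_1p_3$ and of $p_2p_3$, relative to the lengths of these segments. Together with $p_3$ they span $\{x_2=0\}$. Hence $U_{\mu_5}$ has two good critical points $z_1,z_2$, and two nondegenerate critical points $y_1,y_2$ inside the triple, and these four points are affinely independent.

Let $K_6$ consist of $k$-strings at $z_1,z_2$ and single points at $y_1,y_2$. Its normalized potential tends to $kU+|\cdot-y_1|^{-1}+|\cdot-y_2|^{-1}$, where $U=|\cdot-z_1|^{-1}+|\cdot-z_2|^{-1}$. For large $k$ this function has a critical point $y_j+dn$, with $d$ of order $k^{-1/2}$ and $n\to\nabla U(y_j)/|\nabla U(y_j)|$. The Hessian there is
\[
d^{-3}(3n\otimes n-I)+k\big(D^2U(y_j)+o(1)\big).
\]
The points $y_j,z_1,z_2$ are not collinear. So by \eqref{hess}, the restriction of $D^2U(y_j)$ to $\nabla U(y_j)^\perp$ has distinct eigenvalues, and the critical point is good. At the next level we create strings at these two good points and keep strings at $z_1,z_2$. As $k$ is arbitrarily large, $Z=\{z_1,z_2,y_1,y_2\}$ is accessible.

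Give $Z$ the weights $1,1,w,w'$ with $0<w'\ll w\ll1$. The critical point near the midpoint of $z_1z_2$ is good when $w'=0$, by \eqref{hess}, and hence also for small $w'>0$. It then lies in the interior of the tetrahedron spanned by $Z$. An interior point $x$ with barycentric coordinates $b_z$ is critical exactly for the weights proportional to $b_z|x-z|^3$. So every point of a small ball $\mathcal O$ is a good critical point for suitable weights. We add points of $\mathcal O$ to $Z$ one at a time by (A2), giving tiny weights to those already added, and we conclude by (A1).
\end{proof}

\subsection{Prescribing links}
\begin{lem}\label{link}
Let $L$ be a real-analytic link. There is a finite positive measure $\mu$, with compact support disjoint from $L$ and contained in any given neighborhood of $L$, such that $V=\frac12+U_\mu$ equals $1$ on $L$ and $L$ is a nondegenerate critical point of $\mathcal L_V$.
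\end{lem}
\begin{proof}
Let $e_1,e_2$ be an analytic orthonormal normal frame. On the ribbon $\{x+re_1(x):x\in L,\ |r|\ll1\}$ prescribe the value $1+\frac12\langle\kappa,e_1\rangle r+tr^2$ and the normal derivative $\frac12\langle\kappa,e_2\rangle$. The Cauchy--Kovalevskaya theorem gives a harmonic function $V_t$ near $L$ with $V_t=1$ and $2\nabla V_t=\kappa$ on $L$. So $L$ is critical for $\mathcal L_{V_t}$.

The Jacobi operator is $\mathcal J_0+4t\diag(1,-1)$, where $\mathcal J_0$ has leading term $-\partial_\ell^2$. For imaginary $t$, the inverse of $-\partial_\ell^2+4t\diag(1,-1)$ has norm $O(|t|^{-1/2})$ from $L^2$ to $H^1$. So the Jacobi operator is invertible for large imaginary $t$. By the analytic Fredholm theorem it is invertible for some real $t$, which we fix.

The potential $P$ of arclength on $L$ tends to $+\infty$ at $L$. Take a thin closed tube on which $V_t>\frac34$, and $\eta>0$ with $\eta P<\frac14$ on its boundary. Let $V=\min(V_t,\frac12+\eta P)$ in the tube and $V=\frac12+\eta P$ outside. Then $V$ is superharmonic and equals $V_t$ near $L$. We take $\mu=-\Delta V/4\pi$.
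\end{proof}

\begin{prop}\label{config}
Let $Y$ be a closed $3$-manifold which embeds in $S^4$. There are a nondegenerate tower $K_1,\dots,K_J$ which is not $SO(2)$-invariant, real-analytic links $K_{J+1},K_{J+2}$, and constants $c_{J+1},c_{J+2}>0$ with the following properties.
\begin{enumerate}
\item For $i=J+1,J+2$, the link $K_i$ is disjoint from $K_{i-1}$ and is a nondegenerate critical point of $\mathcal L_{V_i}$. Here $V_i=c_i+U_{\mu_{i-1}}$ and $\mu_i=\frac12V_i\,d\ell|_{K_i}$.
\item The stack $\mathbf S(K_1,\dots,K_{J+2})$ is a stabilization of $Y$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $L,L'$ from Proposition \ref{top}, analytic and contained in $\mathcal O$. Apply Lemma \ref{link} to $L'$ to get a measure $\mu'$ supported in $\mathcal O\setminus(L\cup L')$. Approximate $\mu'$ by an atomic measure. In a tiny ball about each atom place an analytic unknot whose length is a large common multiple of the mass of the atom. Let $\widetilde L$ be the union of $L$ and these unknots. For some $t>0$, the potential of $t\,d\ell|_{\widetilde L}$ is then as close as we like to $U_{\mu'}$ in $C^3$ near $L'$.

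Apply Lemma \ref{link} to $\widetilde L$ to get $\mu$ supported in $\mathcal O$. By Lemma \ref{access} there are a tower and $t'>0$ such that $t'U_{\mu_J}$ is as close as we like to $U_\mu$ in $C^3$ near $\widetilde L$. Put $c_{J+1}=1/(2t')$. By nondegeneracy, $\widetilde L$ perturbs to a nondegenerate critical link $K_{J+1}$, and $2t'\mu_{J+1}$ is close to $d\ell|_{\widetilde L}$. With $c_{J+2}=1/(4tt')$, the link $L'$ perturbs to $K_{J+2}$ in the same way. Both links are geodesics of analytic metrics, so they are analytic. Finally, (2) follows from (S1) and (S2).
\end{proof}

\section{Necks at points}
In this section, we fit a small copy of a complete minimal hypersurface to given boundary values over a ball. We write $(x,z)\in\R^3\times\R$ and $H=\dv\nu$.

A \emph{block} is a complete connected embedded minimal hypersurface $M\subset\R^4$ which, outside a compact set, is a union of graphs
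\[
z=h_i-a_i|x|^{-1}+O(|x|^{-2}),\qquad h_0<\dots<h_N .
\]
It has finite total curvature. Adding a point to each end gives a closed manifold $\overline M$. Let $\mathcal K$ be the space of Jacobi fields on $M$ which tend to zero at infinity. We call $M$ \emph{nondegenerate} if every element of $\mathcal K$ is the normal component of a Killing field of $\R^3$. Such fields are $O(|x|^{-2})$.

The three-dimensional catenoid is a block with
\begin{equation}\label{cat}
a_1=-a_0=q,\qquad h_1-h_0=2I\sqrt q,\qquad I=\int_1^\infty(r^4-1)^{-1/2}dr.
\end{equation}
It is nondegenerate. Indeed, its rotationally symmetric Jacobi fields come from vertical translation and dilation, and no nonzero combination of them decays at both ends. Horizontal translations give a positive decaying solution in the first spherical harmonic. Comparison with it excludes the higher harmonics.

We let $m=\infty$ denote the Euclidean ambient metric. For $m<\infty$ we use the round metric $dz^2+\cos^2(z/m)g_{\Sph^3(m)}$ of radius $m$, with normal coordinates $x$ on $\Sph^3(m)$. Let $B$ be a fixed ball centered at $x=0$. Let $\chi\ge0$ be a nonzero cutoff function on $M$, rotationally symmetric if $M$ is a catenoid.

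\begin{prop}\label{point}
Let $M$ be a nondegenerate block with heights $h^*$. There is a smooth family of hypersurfaces $M_h$, for $h$ near $h^*$, with $M_{h^*}=M$ and ends $z=h_i-a_i(h)|x|^{-1}+O(|x|^{-2})$, with the following property.

Let $\sigma\to0$ and $m\ge c/\sigma$, and let $R=(R_i)$ range over a bounded set of Euclidean harmonic functions in $C^{2,1/2}(\overline B)$. There is an embedded hypersurface over $B$, depending smoothly on $(h,R)$, such that:
\begin{enumerate}
\item It is the dilation by $\sigma$ of the graph over $M_h$ of a function which is $o(1)$. Its mean curvature is $\sigma^{-1}\chi\mathsf J$ for some $\mathsf J\in\mathcal K$.
\item Away from $x=0$ it consists of graphs $u_i=\sigma h_i+\sigma^2(R_i-a_i(h)|x|^{-1}+o(1))$. The error vanishes on $\partial B$, and tends to zero in $C^{2,1/2}_{loc}(\overline B\setminus0)$ and in $C^\infty_{loc}(B\setminus0)$.
\item For bounded Killing fields $X$ of the base,
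\[
\int H\langle\nu,X\rangle=4\pi\sigma^4\Big(\sum_ia_i(h)\nabla R_i(0)\cdot X(0)+o(1)\Big).
\]
\end{enumerate}
The error terms tend to zero together with their derivatives in $(h,R)$. If $M$ is a catenoid, so is $M_h$.
\end{prop}
\begin{proof}
We use graphs along a transverse vector field which is vertical on the ends, and the usual weighted H\"older spaces. Let $\mathsf L$ be the Jacobi operator of $M$. On $M\cap\{|x|\le r\}$, for large $r\le\infty$, consider the problem $\mathsf L\phi=\psi+\chi\mathsf J$, with zero boundary values, $\mathsf J\in\mathcal K$ and $\phi\perp\chi\mathcal K$. We claim that
\[
\|\phi\|_{C^{2,1/2}_{-1/2}}+|\mathsf J|\le C\|\psi\|_{C^{0,1/2}_{-5/2}}
\]
uniformly in $r$. The function $|x|^{-1/2}$ is a barrier on the ends. So a sequence of counterexamples has a nonzero limit $(\phi,\mathsf J)$ on $M$, with $\mathsf L\phi=\chi\mathsf J$ and $\phi=O(|x|^{-1/2})$. Pairing with $\mathsf J$ gives $\mathsf J=0$. Then $\phi\in\mathcal K$, so $\phi=0$, a contradiction. The problem has index zero for finite $r$, so it is uniquely solvable, also in the limit $r=\infty$.

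Shift the ends of $M$ by $h-h^*$ using a cutoff. The implicit function theorem with $r=\infty$ gives $M_h$, with mean curvature in $\chi\mathcal K$. For the catenoid, uniqueness shows that $M_h$ is a catenoid.

Now dilate the problem over $B$ by $1/\sigma$. The boundary values in (2) differ from those of $M_h$ by $O(\sigma)$, so the difference has an extension of weighted norm $O(\sigma^{1/2})$. The ambient curvature changes $H$ by $O(\sigma^4)$, which has weighted norm $O(\sigma^{3/2})$. The contraction principle gives a solution $\phi$ of norm $O(\sigma^{1/2})$, which proves (1).

The error in (2) is $O(|x|^{-1/2}+\sigma|x|^{-2})$. It vanishes on $\partial B$, and its Laplacian tends to zero away from the origin. Any limit is therefore harmonic with a removable singularity, and so vanishes. The same arguments apply to the equation differentiated in $(h,R)$.

The integral in (3) is minus the conormal flux of $X$ through the boundary. If $n$ is the normal of $\partial B$, it equals
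\[
\sum_i\int_{\partial B}\Big((X\cdot\nabla u_i)\partial_nu_i-\tfrac12|\nabla u_i|^2X\cdot n\Big)+O(\sigma^5).
\]
Substituting (2) gives (3).
\end{proof}

\section{Necks along knots}
In this section, we construct a thin neck along a knot with given boundary values over a tube.

\subsection{Setting and statement}\label{setting}
Let $K$ be a real-analytic knot, and let $R^*_\pm$ be harmonic near $K$ with $V^*=R^*_+-R^*_->0$. Parametrize $K$ by $\gamma_*(s)$, $s\in\R/2\pi\mathbb Z$, with speed proportional to $(V^*)^2$. Fix an analytic orthonormal normal frame $e_1^*,e_2^*$. For any frame we write $e(\theta)=e_1\cos\theta+e_2\sin\theta$. Let
\[
T=\{\gamma_*+\varrho V^*(\gamma_*)e^*(\theta):0\le\varrho\le\rho_0\},
\]
and let $T'\subset T$ be the part where $\varrho\ge\rho_0/2$. We choose $\rho_0$ small, then $w$ and $\delta$ small, and finally let $\epsilon\to0$. Put
\[
\lambda=|\log\epsilon|,\qquad\tau=\frac{\epsilon}{2\lambda},\qquad\Lambda=e^{\sqrt\lambda}.
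\]
Thus $\lambda^C\ll\Lambda\ll\epsilon^{-1/C}$ for every $C$, while $\log\Lambda=o(\lambda)$ and $e^{-\Lambda}=O(\epsilon^\infty)$. Let $\Pi_j$ be the Fourier projection in $s$ to frequencies of absolute value at most $\Lambda^j$.

For a Sobolev space $X$, let $X_w$ consist of those functions whose translates in $s$ extend to a bounded holomorphic map from the strip $\{|\operatorname{Im}|<w\}$ to $X$. The projections $\Pi_j$ have norm one on $X_w$. Our parameters are $p=(g,R)$, where:
\begin{itemize}
\item $g=(g_1,g_2)\in\Pi_2H^3_w$ defines the curve $\gamma=\gamma_*+g_1e_1^*+g_2e_2^*$;
\item $R=(R_-,R_+)$ is a pair of harmonic functions on $T$, normed by their boundary values in $H^{12}(\partial T)_w$.
\end{itemize}
Let $\mathcal U$ be the complex ball of radius $\delta$ about $(0,R^*)$. We write $V=R_+-R_-$ and $\alpha=|\gamma'|$. Let $\kappa$ be the curvature vector of $\gamma$, and let $e_1,e_2$ be the normal frame of $\gamma$ obtained from $e_1^*,e_2^*$ by the Gram--Schmidt process.

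All formulas are extended holomorphically to complex $s$ and $p$. For small $w$, the functions $R_\pm$ are bounded in $H^{12}(T)_w$, because the Laplacian has analytic coefficients in tube coordinates. They also extend holomorphically to a fixed complex neighborhood of $\overline{T\setminus T'}$.

\begin{prop}\label{knot}
There are holomorphic maps $p\mapsto u_\pm\in C^{2,1/2}(T')$ and $p\mapsto f=(f_1,f_2)\in\Pi_2H^1_w$ on $\mathcal U$, real for real $p$, with the following properties.
\begin{enumerate}
\item Uniformly on $\mathcal U$, with $\mu=\frac12V\,d\ell|_\gamma$,
\[
u_\pm=\epsilon R_\pm\mp\tau(U_\mu+o(1)),\qquad f_j=\pi\epsilon\big(\Pi_2(\alpha\langle2V\nabla V-V^2\kappa,e_j\rangle)+o(1)\big).
\]
The first expansion also holds in $H^{12}(\partial T)_w$.
\item Let $p_\epsilon(\zeta)$, for $\zeta$ in a small fixed interval about $0$, be real paths along which $f=\Pi_1f$ and which converge in $C^1$ to $(0,(1+\zeta)R^*)$. For $\zeta$ outside a set of measure $o(1)$, the maps $u_\pm,f$ can be changed holomorphically by $O(\epsilon^\infty)$ on a ball of radius $\epsilon^C$ about $p_\epsilon(\zeta)$ so that the following holds.

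For real $p$ in this ball with $f=\Pi_1f$, the graphs of $u_\pm$ extend to an embedded hypersurface over $T$ which joins them by a neck along $\gamma$. It is minimal if $f=0$. Its mean curvature is supported within $O(\tau)$ of $\gamma$, and for Killing fields $X$ of $\R^3$,
\[
\int H\langle\nu,X\rangle=\tau^2\int\sum_jf_j\big(\langle e_j,X\circ\gamma\rangle+o(1)\big)ds.
\]
\item If in (2) $f=0$, then every Jacobi field of this hypersurface whose vertical boundary values lie in $H^{12}(\partial T)_w$ is induced by a variation $\dot p$ with $\dot f=0$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. Put $w'=w-\Lambda^{-2}$. We write $\tO(E)$ for a quantity bounded by $\Lambda^CE$ on the strip of width $w'$, and by $\lambda^CE$ on the strip of width $w/2$. For explicit quantities these bounds include the finitely many derivatives in $s,t,\theta$ that we use.

\subsection{The first approximation}
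For $\beta\in\Pi_3H^2_w$, let $P$ be the potential of $\frac12\beta\,d\ell|_\gamma$. By Lemma \ref{pot}, at the point $\gamma+x$ with $x=\rho e(\theta)$,
\[
P=-\beta(1+\tfrac12\kappa\cdot x)\log\rho+N_0+N_1\cdot x+\tO(\rho^2|\log\rho|).
\]
Here $N_0,N_1$ are linear in $\beta$, and $\|N_0\|_{H^2_w}+\|N_1\|_{H^1_w}\le C\log\Lambda\,\|\beta\|_{H^2_w}$. Since $\log\Lambda=o(\lambda)$, the contraction principle solves
\[
\beta=\Pi_3\Big(V\circ\gamma-\lambda^{-1}\big(\beta\log(4\lambda/\beta)+N_0\big)\Big),
\]
with $\beta=V\circ\gamma+o(1)$ in $H^2_w$. On the strip of width $w'$, omitting $\Pi_3$ makes an error $O(\epsilon^\infty)$. So $\beta\log\frac2{\tau\beta}+N_0=\lambda V\circ\gamma+O(\epsilon^\infty)$ there. Put
\[
u^0_\pm=\epsilon R_\pm\mp\tau P,\qquad \bar h=\tfrac\epsilon2(R_++R_-)\circ\gamma,\qquad B_\pm=\pm2\lambda\nabla R_\pm-N_1+\tfrac12\beta\kappa\log\rho .
\]
Then, for $|\rho|\ge c\tau$,
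\begin{equation}\label{match}
u^0_\pm-\bar h\mp\tau\beta\log\frac{2\rho}{\tau\beta}=\pm\tau\rho\,e(\theta)\cdot B_\pm+\tO(\tau\rho^2).
\end{equation}

We use coordinates $(s,t,\theta)$ with $|t|\le t_0$, where $\varrho=\tau\cosh t$ and $\tau\cosh t_0=\rho_0$. Let $\chi_0$ be a cutoff equal to $0$ for $\varrho\le\rho_0/3$ and to $1$ for $\varrho\ge\rho_0/2$. Let $\chi_1$ equal $0$ for $|t|\le2$ and $1$ for $|t|\ge3$. Put $l=(1-\chi_0)\log(2\cosh t)+\chi_0|t|$, and define $F=(y,z)$ by
\begin{align*}
y&=(1-\chi_0)\big(\gamma+\varrho\beta e(\theta)\big)+\chi_0\big(\gamma_*+\varrho V^*(\gamma_*)e^*(\theta)\big),\\
z&=\bar h+\tau\beta t+\chi_1\big(u^0_\pm(y)-\bar h\mp\tau\beta l\big)\qquad\text{for }\pm t\ge0.
\end{align*}
Over $T'$ this is the pair of graphs of $u^0_\pm$. For $|t|\le2$ it is the catenoidal tube $F_c=(\gamma+\varrho\beta e(\theta),\bar h+\tau\beta t)$.

For real $p$, the map $F$ is an embedding. Indeed, the upper half lies above the lower half by \eqref{match} where $\varrho\le\Lambda^{-1}$, and because $\tau P=O(\tau\log\Lambda)=o(\epsilon)$ elsewhere.

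Let $\nu^0=\sech t\,e(\theta)-\tanh t\,\partial_z$ and $\nu^0_j=\langle\nu^0,e_j\rangle$. Let $\mathbf n$ be a combination of $e(\theta)$ and $\partial_z$, with coefficients depending on $t$, such that $\langle\mathbf n,\nu^0\rangle=1$. We take $\mathbf n=\nu^0$ for $|t|\le1$, and $\mathbf n$ vertical for $|t|\ge2$. Let $\cH(\phi)$ be the gradient of $\tau^{-2}\operatorname{Area}(F+\tau\phi\mathbf n)$ in $L^2(ds\,dt\,d\theta)$. Unmarked norms and integrals refer to this measure. Put $\cD=(\varrho\partial_s,\partial_t,\partial_\theta)$. Then $\cH(\phi)$ is a holomorphic function of $(\phi,\cD\phi,\cD^2\phi)$ near zero, with coefficients $\tO(1)$.

Differentiating $F$ and using \eqref{match}, we find $|\nabla\phi|^2dA=G(\cD\phi,\cD\phi)\,ds\,dt\,d\theta$ and
\begin{equation}\label{geom}
\begin{gathered}
G=\diag(\beta^2/\alpha,\alpha,\alpha)+O(\varrho)+\tO(\tau),\qquad \nu=\nu^0+\tO(\tau),\\
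|A|^2dA=(2\alpha\sech^2t+\tO(\tau))\,ds\,dt\,d\theta .
\end{gathered}
\end{equation}
The pointwise bound $O(\varrho)$ involves only $\|\gamma\|_{C^2}$ and $\|\beta\|_{C^1}$. Its constant is independent of $\rho_0$ once $\delta$ is small.

The normal slices of $F_c$ are exact catenoids, and the component of its normal along $\gamma$ is $\tO(\tau)$. Computing $\dv\nu$ in Fermi coordinates gives
\begin{equation}\label{Hc}
H(F_c)=-\kappa\cdot\nu^0+\tO(\tau).
\end{equation}
With \eqref{match} this gives $H(F)=\tO(1)$ for $|t|\le3$. For $|t|\ge3$, $F$ is the graph of $u^0_\pm+\tO(\tau^3\varrho^{-2})$, and $\Delta u^0_\pm=0$. In the minimal surface equation, the terms of order $\tau^3\varrho^{-4}$ cancel because the catenoid is minimal. The remaining terms are $\tO(\tau^3\varrho^{-3})$ by \eqref{match}. Thus
\begin{equation}\label{H0}
\cH(0)=\tO(\tau\sech t).
\end{equation}

With $\eta=\langle\mathbf n,\nu\rangle\phi$, the Hessian of $\tau^{-2}\operatorname{Area}$ is
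\begin{equation}\label{second}
\cQ(\phi)=\int\Big(|\nabla\eta|^2-|A|^2\eta^2+H\big(H\eta^2-2\phi\,\mathbf n^\top\!\cdot\nabla\eta+\phi^2A(\mathbf n^\top,\mathbf n^\top)\big)\Big)dA.
\end{equation}
Its model is
\[
\cQ_0(\phi)=\int\frac{\beta^2}\alpha\varrho^2\phi_s^2+\int\alpha\,\mathfrak q(\phi)\,ds,\qquad \mathfrak q(\phi)=\int(\phi_t^2+\phi_\theta^2-2\phi^2\sech^2t)\,dt\,d\theta .
\]

\subsection{The truncated equation}
Let $\varphi(t)>0$ be the first Dirichlet eigenfunction of
\[
\varphi''+2\varphi\sech^2t=\omega^2\varphi\cosh^2t
\]
on $[-t_0,t_0]$, normalized by $\int\varphi^2\cosh^2t\,dt\,d\theta=1$. As $t_0\to\infty$ it converges to the ground state $\varphi_\infty$ of the catenoid, with uniform superexponential decay, and $\omega$ tends to a positive limit. Put $Z_0=\varphi\cosh^2t$. For $j=1,2$, let $Z_j$ be $\nu^0_j$ times an even cutoff supported in $|t|<1$, normalized by $\int Z_j\nu^0_j\,dt\,d\theta=1$. We write $[\phi]_j=\int\phi Z_j\,dt\,d\theta$, which is a function of $s$.

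\begin{lem}\label{fiber}
Let $\psi(t,\theta)$ be real, vanish at $t=\pm t_0$, and satisfy $[\psi]_0=0$. Then $\mathfrak q(\psi)\ge0$. If also $[\psi]_1=[\psi]_2=0$, then
\[
\int(\psi^2+\psi_t^2+\psi_\theta^2)\,dt\,d\theta\le C\lambda^3\mathfrak q(\psi),\qquad\int\varrho(\psi_t^2+\psi_\theta^2)\,dt\,d\theta\le C\rho_0\mathfrak q(\psi).
\]
\end{lem}
\begin{proof}
The Gauss map identifies $\mathfrak q$ with $\int_{\Sph^2}(|\nabla\psi|^2-2\psi^2)$. This form has index one, which gives the first claim. Its kernel is spanned by $\nu_1^0,\nu^0_2$ and $\tanh t$. It is coercive modulo this kernel on the $\mathfrak q$-orthogonal complement of $\varphi_\infty$. The functional $[\,\cdot\,]_0$ converges in the dual of $H^1(\Sph^2)$ to a multiple of $\mathfrak q(\cdot,\varphi_\infty)$. Hence $\|\psi-b\tanh t\|^2_{H^1(\Sph^2)}\le C\mathfrak q(\psi)$ for some constant $b$. The boundary condition gives $b^2\le Ct_0\mathfrak q(\psi)$. Both estimates follow, using the Poincar\'e inequality in $t$ and $\int\varrho\sech^4t\,dt\le C\tau$.
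\end{proof}

We now solve, with zero boundary values,
\begin{equation}\label{trunc}
\cH(\phi)=\sum_{j=0}^2\hat f_j(s)Z_j,\qquad\Pi_2\hat f_0=0,\qquad[\phi]_1=[\phi]_2=(1-\Pi_2)[\phi]_0=0 .
\end{equation}
A function satisfying these constraints has the form $\psi+a(s)\varphi$, where $a=\Pi_2a$ and all $[\psi]_j$ vanish. The two summands are $\cQ_0$-orthogonal, and
\[
\cQ_0(a\varphi)=\int\Big(\frac{\beta^2}\alpha\tau^2a'^2-\omega^2\alpha a^2\Big)ds.
\]
The functions $\alpha,\beta$ are close to positive functions, and $\tau\Lambda^2\to0$. So \eqref{geom}, \eqref{second} and Lemma \ref{fiber} give, for small $\rho_0$,
\[
\operatorname{Re}\cQ(\psi+a\varphi,\bar\psi-\bar a\varphi)\ge c\Big(\|\varrho\psi_s\|^2+\int\big(\mathfrak q(\psi,\bar\psi)+|a|^2\big)ds\Big).
\]
By the Lax--Milgram theorem, the linearization of \eqref{trunc} is uniquely solvable, with an $L^2$ bound $\tO(1)$.

Let $E^k$ be the space with norm $\sum_{j\le k}(\|\cD^j\phi\|+\|\partial_s\cD^j\phi\|)$. The Sobolev inequalities in $s$ and in $(t,\theta)$ show that $E^2$ is an algebra contained in $L^\infty$. The constraints commute with translation in $s$, so the energy estimate also applies to $s$-derivatives. We then bound the multipliers by pairing the equation with $\varphi$ and $Z_j$. Finally we apply local elliptic estimates in the metric $\varrho^{-2}ds^2+dt^2+d\theta^2$, which has bounded geometry. It follows that the inverse has norm $\tO(1)$ from $E^2$ to $E^4$.

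By \eqref{H0} and the contraction principle, \eqref{trunc} has a solution $\hat\phi$ with $\|\hat\phi\|_{E^4}=\tO(\tau)$ and $\hat f_j=\tO(\tau)$. The argument applies to every complex translate of the coefficients. By uniqueness, the solution is holomorphic in $p$ and in $s$ on the strip of width $w'$. Hence
\begin{equation}\label{tail}
\hat f_0,\quad(1-\Pi_2)\hat f_1,\quad(1-\Pi_2)\hat f_2\quad\text{are }O(e^{-c\Lambda^2})\text{ for real }s .
\end{equation}
Let $u_\pm$ be the graph functions of $F+\tau\hat\phi\mathbf n$ over $T'$, and let $f_j=\Pi_2\hat f_j$.

\begin{proof}[Proof of Proposition \ref{knot}(1)]
We have $u_\pm=u^0_\pm+\tO(\tau^2)$, with equality $u_\pm=u^0_\pm$ on $\partial T$. This gives the first expansion.

Next, $\hat f_j=\int\cH(\hat\phi)\nu_j^0\,dt\,d\theta$. Put $L_0=\partial_t^2+\partial_\theta^2+2\sech^2t$. The linearization of $\cH$ is $-\alpha L_0-\alpha^{-1}\beta^2\varrho^2\partial_s^2$ plus terms with coefficients $\tO(\varrho)$. Since $L_0\nu_j^0=0$ and $|\varrho\nu^0_j|\le\tau$, integration by parts gives
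\[
\hat f_j=\int\cH(0)\nu^0_j\,dt\,d\theta+\tO(\tau^2)\qquad\text{in }L^2(ds).
\]
Define $t_1>0$ by $\tau\cosh t_1=\sqrt\tau$. By \eqref{H0}, the region $|t|>t_1$ contributes $\tO(\tau^2)$. For $|t|\le t_1$ write $F=F_c+\tau\psi\mathbf n$. By \eqref{match}, $\psi=\tO(\varrho)$, and $\psi=-\beta\varrho\,e(\theta)\cdot B_\pm+\tO(\tau)$ near $t=\pm t_1$. By \eqref{Hc},
\[
\cH(0)=-\alpha\beta^2\tau\cosh^2t\;\kappa\cdot\nu^0-\alpha L_0\psi+\tO(\varrho^2).
\]
We pair this with $\nu_j^0$ and apply Green's formula to the second term. With $B_\pm$ evaluated at $\rho=\beta\sqrt\tau$, we get
\begin{align*}
\hat f_j&=\pi\alpha\beta\tau\,\langle-2\beta t_1\kappa+2B_++2B_-+\beta\kappa,\,e_j\rangle+\tO(\tau^{3/2})\\
&=\pi\alpha\beta\tau\Big\langle4\lambda\nabla V-2\beta\kappa\log\frac2{\tau\beta}-4N_1+\beta\kappa,\,e_j\Big\rangle+\tO(\tau^{3/2}).
\end{align*}
The projection $\Pi_2$ maps $L^2_{w'}$ to $H^1_w$ with norm $O(\Lambda^2)$. The second expansion now follows from $\beta=V\circ\gamma+o(1)$, $N_1=o(\lambda)$ and $2\lambda\tau=\epsilon$.
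\end{proof}

\subsection{The Hessian at all frequencies}
We now take $s$ real, so that $\tO$ hides only powers of $\lambda$. The parameter $p$ may still be complex. Let $\cQ$ be the Hessian at $\hat\phi$, where \eqref{geom} still holds. Let $\mathcal X$ be the space of $H^1$ functions with zero boundary values and $\Pi_1[\phi]_1=\Pi_1[\phi]_2=0$. Let $\mathcal X'\subset\mathcal X$ be defined by $[\phi]_0=0$. For $\phi=\phi'+a\varphi$ with $\phi'\in\mathcal X'$, put
\[
\|\phi\|_*^2=\|\varrho\phi_s\|^2+\int\big(\mathfrak q(\phi',\bar\phi')+|a|^2\big)ds .
\]

\begin{lem}\label{form}
On $(\mathcal X,\|\cdot\|_*)$ the bilinear form $\cQ-\cQ_0$ has norm at most $C\rho_0+o(1)$. Its norm is $o(1)$ if one argument is restricted to functions $a(s)\varphi$.
\end{lem}
\begin{proof}
The difficulty is that horizontal translations of the neck have very small norm. We treat them by using the exact identity $\Delta\nu+|A|^2\nu=\nabla H$.

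Let $\|\phi\|_*=1$ and $b=([\phi]_1,[\phi]_2)$. Since $\Pi_1b=0$,
\begin{equation}\label{b}
\tau\|b'\|_{L^2}\le C,\qquad\tau\|b\|_{L^2}\le C\Lambda^{-1}.
\end{equation}
Let $\chi_2(t)$ equal $1$ for $\varrho\le\Lambda^{-1/2}$ and $0$ for $\varrho\ge2\Lambda^{-1/2}$. Put
\[
X=\chi_2\sum_jb_je_j,\qquad\psi=\eta-\langle X,\nu\rangle,\qquad\psi^0=\phi-\langle X,\nu^0\rangle .
\]
We have $\mathfrak q(\chi_2\nu^0_j)=\int(\chi_2'\nu_j^0)^2dt\,d\theta\le C\tau^2\Lambda$. So by \eqref{b} and the Cauchy--Schwarz inequality for $\mathfrak q$ on $\{[\,\cdot\,]_0=0\}$, the functions $\mathfrak q(\psi^0)$ and $\mathfrak q(\phi)$ differ by $o(1)$ in $L^1(ds)$. Lemma \ref{fiber} applies to $\psi^0-a\varphi$. It shows that $\psi^0$ and $\Theta^0=(\varrho\phi_s,\psi^0_t,\psi^0_\theta)$ are $\tO(1)$ in $L^2$, and that $\int\varrho|\Theta^0|^2\le C\rho_0$. If $\phi=a\varphi$, the last integral is $O(\tau)$.

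Let $\Theta=d\eta-\langle X,d\nu\rangle=d\psi+\langle dX,\nu\rangle$, written in the frame $\cD$. By \eqref{geom} and \eqref{b},
\[
\tau\|\phi\|+\|\psi-\psi^0\|+\|\Theta-\Theta^0\|=\tO(\Lambda^{-1/2}).
\]
Expanding $|\nabla\eta|^2$ and integrating by parts gives
\begin{multline*}
\int(|\nabla\eta|^2-|A|^2\eta^2)\,dA=\int(|\Theta|^2-|A|^2\psi^2)\,dA\\
+\int\Big(\langle\nabla X,\nu\rangle\cdot\langle X,\nabla\nu\rangle-(2\psi+\langle X,\nu\rangle)\big(\langle\nabla X,\nabla\nu\rangle+\langle X,\nabla H\rangle\big)\Big)dA.
\end{multline*}
The first integral on the right is $\cQ_0(\phi)+o(1)$, plus the integral of a quadratic form in $\Theta^0$ with coefficients $O(\varrho)$. We show that all the other terms are $o(1)$.

The horizontal part of $\nu$, and its derivatives in $s,t,\theta$, are $\tO(\tau/\varrho)$. The off-diagonal entries of $G$ are $\tO(\varrho)$. Hence the density of $\langle\nabla X,\nabla\nu\rangle dA$ is $\tO(\tau\varrho|b'|+\tau\Lambda^{1/2}|b|)$, supported in $\varrho\le2\Lambda^{-1/2}$. By \eqref{b}, its pairing with $\psi$ is $\tO(\Lambda^{-1/2})$. The two terms which are quadratic in $X$ and do not contain $H$ have density $\tO(\tau^2|b||b'|+\tau^2\Lambda|b|^2)$. They contribute $\tO(\Lambda^{-1})$.

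By \eqref{tail}, up to a negligible error, $H$ is supported in $|t|<1$ and equals $\sum_{j=1}^2\hat f_jZ_j/(\tau\alpha\beta^2\cosh^2t)+\tO(\tau)$. So $\nabla H\,dA$ has density $\tO(\tau)$, and its pairing with $\psi X$ is $\tO(\Lambda^{-1})$. The leading part of $\langle X,\nu\rangle\langle X,\nabla H\rangle dA$ is odd under $\theta\mapsto\theta+\pi$ and integrates to zero. The rest has density $\tO(\tau^2|b|^2)$.

Finally, the terms containing $H$ in \eqref{second} have density $\tO(\tau^2|\phi|(|\phi|+|\cD\phi|))$, because $\mathbf n^\top=\tO(\tau)$ for $|t|\le1$. They too contribute $o(1)$. The lemma follows by polarization.
\end{proof}

\subsection{Avoiding resonance}
\begin{proof}[Proof of Proposition \ref{knot}(2)]
By Lemma \ref{form}, $\cQ$ is coercive on $\mathcal X'$. Eliminating $\mathcal X'$ leaves a Schur complement on $H^1(S^1)$, holomorphic in $p\in\mathcal U$:
\[
\mathcal S_p(a)=\int\Big(\frac{V(\gamma)^2}{\alpha}\tau^2a'^2-\omega^2\alpha a^2\Big)ds+o(1)\int(\tau^2|a'|^2+|a|^2)\,ds.
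\]
By the Cauchy estimates, along the given path
\[
\frac{d}{d\zeta}\mathcal S_{p_\epsilon(\zeta)}(a)=2(1+\zeta)\int\frac{V^*(\gamma_*)^2}{|\gamma_*'|}\tau^2a'^2\,ds+o(1)\int(\tau^2a'^2+a^2)\,ds .
\]
Along the path $\mathcal S$ is real and symmetric. An $L^2$-normalized eigenfunction with small eigenvalue has $\int\tau^2a'^2$ bounded above and below. Hence each ordered eigenvalue increases at a definite rate whenever it is near zero. It lies in $[-\tau^2,\tau^2]$ only for a set of $\zeta$ of measure $O(\tau^2)$. By the min-max principle, only $O(1/\tau)$ eigenvalues come near zero. So outside a set of $\zeta$ of measure $O(\tau)$, there is no eigenvalue in $[-\tau^2,\tau^2]$.

Fix such a $\zeta$. Then $\cQ$ is invertible on $\mathcal X$, and the inverse is bounded by $\tau^{-C}$ from $E^2$ to $E^4$, by the regularity argument above. This persists on a complex ball of radius $\epsilon^{C}$ about $p_\epsilon(\zeta)$, after increasing $C$.

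Let $\mathcal U'=\{p:f=\Pi_1f\}$. By (1), the derivative of $f/\epsilon$ in $g$ near the path is close to $\Pi_2$ composed with an operator with leading term $-c\,\partial_s^2$. So $\mathcal U'$ is locally a graph over the variables $(\Pi_1g,R)$, with uniform bounds. For $p\in\mathcal U'$ in our ball, \eqref{tail} and the contraction principle give $\phi\in\hat\phi+\mathcal X$ with
\[
\cH(\phi)=\tilde f_1Z_1+\tilde f_2Z_2,\qquad\tilde f=\Pi_1\tilde f,\qquad\|\phi-\hat\phi\|_{E^4}+\|\tilde f-f\|_{L^2}=O(e^{-c\Lambda^2}).
\]
As $\tilde f-f$ has frequencies at most $\Lambda$, its norm in $H^1_w$ is $O(\Lambda e^{w\Lambda-c\Lambda^2})=O(\epsilon^\infty)$. We add these corrections to $u_\pm$ and $f$, regarding them as functions of $(\Pi_1g,R)$. This does not change $\mathcal U'$. The hypersurface $F+\tau\phi\mathbf n$ has the stated properties, because $\int Z_j\nu^0\,dt\,d\theta=e_j$.
\end{proof}

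\begin{proof}[Proof of Proposition \ref{knot}(3)]
Let $\mathcal Y$ be the space of functions which the linearization of $\cH$ sends to $\sum_{j=1}^2f_jZ_j$ for some $f=\Pi_1f$. Every $\dot p$ tangent to $\mathcal U'$ induces an element of $\mathcal Y$, with multiplier $\dot f$. It suffices to show that all elements with boundary values in $H^{12}(\partial T)_w$ arise in this way.

By (1), the boundary values vary by $\epsilon(\dot R+o(\|\dot p\|))$. So they and $\Pi_1\dot g$ can be prescribed freely. Let $d$ be the dimension of the space of $\Pi_1\dot g$. The elements of $\mathcal Y$ with zero boundary values form a space of dimension at most $d$, since $\mathcal Y\cap\mathcal X=0$. It remains to show that $\dot p=0$ if the induced normal variation vanishes.

In that case $\dot R=o(\|\dot p\|)$. On the waist $t=0$, the normal variation is $\langle\dot\gamma,e(\theta)\rangle$ plus two errors. One is $\tO(\tau)\|\dot p\|$ on the strip of width $w'$, and the other is $O(e^{-c\Lambda^2})\|\dot p\|$ for real $s$. Solving for $\dot g$ and applying $\Pi_1$ gives $\|\Pi_1\dot g\|_{H^3_w}=o(\|\dot p\|)$. Since $\mathcal U'$ is a graph over $(\Pi_1g,R)$, we get $\dot p=0$.
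\end{proof}

\section{Minimal hypersurfaces in $\R^4$ with prescribed topology}
In this section, we glue the necks of Sections 4 and 5 along the configuration of Proposition \ref{config}. Put $N=J+2$. The following statement implies Theorem \ref{euclid}.

\begin{thm}\label{block}
For small $\epsilon$ there is a nondegenerate block $M$ with $\overline M=\mathbf S(K_1,\dots,K_N)$. As $\epsilon\to0$, we have $a_0/a_1\to-1$, and $a_i=o(a_1)$ and $h_i-h_{i-1}=o(h_1-h_0)$ for $i\ge2$.
\end{thm}
\begin{proof}
\emph{Step 1: the pieces.} Multiply all the $q_i$ and $c_i$, and hence all the $\mu_i$, by $1+\zeta$, where $\zeta$ is small. This preserves the balancing and the nondegeneracy. Put $\epsilon_0=\epsilon$, $h_0=0$, and
\begin{align*}
\epsilon_i&=\epsilon_{i-1},&h_i-h_{i-1}&=2I\sqrt{\epsilon_iq_i}&&\text{if $K_i$ is finite},\\
\epsilon_i&=\epsilon_{i-1}/(2|\log\epsilon_{i-1}|),&h_i-h_{i-1}&=\epsilon_{i-1}c_i&&\text{if $K_i$ is a link}.
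\end{align*}

For each point of a finite level $K_i$, apply Proposition \ref{point} to the catenoid \eqref{cat} with $q=q_i$ and $\sigma^2=\epsilon_i$. We use a small ball with variable center, and place the ends at heights $h_{i-1},h_i$. For each component of a link $K_i$, apply Proposition \ref{knot} with $\epsilon_{i-1}$ in place of $\epsilon$, and with $R^*$ the value of $(-U_{\mu_{i-1}},c_i)$ at $\zeta=0$. We raise this piece by $h_{i-1}$. The balls and tubes are taken so thin that those of equal or consecutive levels are disjoint.

The unknowns are the centers of the balls, the functions $g$ of the tubes, and the harmonic pairs $R$ of all the pieces. They determine measures close to the $\mu_i$, which we again denote by $\mu_i$. We put $\mu_0=\mu_{N+1}=0$.

\emph{Step 2: the sheets.} Let $\mathcal M(u)=\dv(\nabla u/\sqrt{1+|\nabla u|^2})$. Each of the two graph functions $u$ of a piece of level $i$ has a regular part $u^{\rm reg}$, of the form $\text{const}+\epsilon_{i-1}R_\pm$. Put $\hat u=u^{\rm reg}+\chi(u-u^{\rm reg})$, where $\chi$ now equals $1$ near the boundary of the ball or tube and is supported in a thin collar.

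Let $S_i$ be the sum of the functions $\chi'\mathcal M(\hat u)$ over all graphs belonging to sheet $i$. Here $\chi'$ is a cutoff supported in the interior of the ball or tube, equal to $1$ wherever $\chi\ne1$. Then $S_i=O(\epsilon_i)$. The contraction principle in $C^{2,1/2}_{-1/2}(\R^3)$ gives $W_i$ with $\mathcal M(W_i)=S_i$ and $W_i\to h_i$ at infinity.

Put $\theta_i=1$ if $K_{i+1}$ is a finite level, and $\theta_i=0$ otherwise. The expansions of the pieces give
\begin{equation}\label{sheet}
W_i=h_i+\epsilon_i\big(-U_{\mu_i}+\theta_iU_{\mu_{i+1}}+o(1)\big)
\end{equation}
outside the pieces and near their boundaries. The convergence is $C^1$ in the unknowns and in $\zeta$. Near the boundaries of the pieces, $W_i$ solves the minimal surface equation. So interior analytic estimates, for this equation and its linearization, show that \eqref{sheet} also holds in $H^{12}(\partial T)_w$ for each tube $T$, if $w$ is small.

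\emph{Step 3: matching and balancing.} We require each $u$ to agree with the corresponding $W$ on the boundary of its piece. We also require the forces to vanish. For a tube this means $f=0$. For a ball it means that the integral in Proposition \ref{point}(3) vanishes for all translations $X$.

Rigid motions make this system degenerate. So we fix six unknowns and omit the six corresponding force equations:
\begin{itemize}
\item the center of the ball of level $1$;
\item the first Fourier modes of the $x_3$-component of $g$ at level $2$;
\item the angular coordinate of one point of the tower which is off the axis.
\end{itemize}

After division by their natural scales, the equations are $C^1$-close to the following limit equations, with $\Pi_2$ applied to those for $g$. On a ball of level $i$ with center $x$,
\[
R_+=-U_{\mu_i-q_i\delta_x}+\theta_iU_{\mu_{i+1}},\qquad R_-=U_{\mu_i-q_i\delta_x}-U_{\mu_{i-1}},\qquad\nabla(R_+-R_-)(x)=0.
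\]
For $i\ge3$, the last equation is $\nabla_x\mathcal W=0$. On a tube of level $i$, we get $R=(-U_{\mu_{i-1}},c_i)$ and the Euler--Lagrange equation of $\mathcal L_{V_i}$.

Our configuration solves this limit system. The linearization is block triangular. Its diagonal blocks are identities, the Hessian of $\mathcal W$ and the Jacobi operators of the links, and they are invertible after the six deletions. By our choice of parametrization, each Jacobi operator is a compact perturbation of a constant multiple of $1-\partial_s^2$. So its compressions by $\Pi_2$ are uniformly invertible.

The implicit function theorem therefore gives a solution for every $\zeta$, and these solutions converge in $C^1(d\zeta)$. In each tube they form a path as in Proposition \ref{knot}(2). We choose $\zeta$ outside the finitely many exceptional sets and pass to the corrected maps. The corrections are $O(\epsilon^\infty)$ in $C^1$ on a ball of radius $\epsilon^C$, so the corrected system also has a solution.

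Over each ball or tube, $W_i$ and $\hat u$ now solve the same Dirichlet problem, so they coincide. Hence the pieces and the sheets form a smooth hypersurface $M$.

Its mean curvature vector measure is a combination of six vector measures, whose coefficients are the omitted forces. After normalization, these converge to three independent point forces at the origin, the forces $\cos s\,\partial_{x_3}ds$ and $\sin s\,\partial_{x_3}ds$ on $K_2$, and an angular point force off the axis. They pair nondegenerately with the six Killing fields of $\R^3$. On the other hand, $\int_MH\langle\nu,X\rangle=0$ for every such Killing field $X$, because its flux through the sphere $|x|=r$ is $O(1/r)$. So the omitted forces vanish, and $M$ is minimal.

\emph{Step 4: embeddedness.} Let $z_i=\frac12(h_{i-1}+h_i)$, with $z_0=-\infty$ and $z_{N+1}=\infty$. We have $h_i-z_i\gg\epsilon_i$. Also, either $z_{i+1}-h_i\gg\epsilon_i$, or $\theta_i=0$ and $z_{i+1}-h_i=\frac12c_{i+1}\epsilon_i$. Since $U_{\mu_i}\ge0$, \eqref{sheet} shows that sheet $i$ lies in $\{z_i<z<z_{i+1}\}$ outside its pieces.

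By the maximum principle, a piece of level $i$ lies in $\{z_{i-1}<z<z_{i+1}\}$. Pieces of equal or consecutive levels lie over disjoint domains. So $M$ is embedded, and it is a block with the required topology. The statements about $a_i$ and $h_i$ follow from \eqref{sheet} and from $\epsilon_i=o(\epsilon)$ for $i\ge2$.

\emph{Step 5: nondegeneracy.} Let $\mathsf J\in\mathcal K$. On each piece, $\mathsf J$ is induced by a variation of the unknowns of that piece which annihilates its force. For a tube this is Proposition \ref{knot}(3). For a ball, we move the center to arrange the orthogonality condition in the proof of Proposition \ref{point}, and choose $\dot R$ to match the boundary values. Uniqueness for the linear problem in that proof then gives the claim.

The vertical variation of sheet $i$, extended over the pieces by the variation of $\hat u$, decays and solves the linearization of $\mathcal M(W_i)=S_i$. So it is the variation of $W_i$. Therefore $\mathsf J$ is induced by a solution of the linearized matching and force equations.

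By Step 3, these solutions form a space of dimension at most six. No nonzero Killing field of $\R^3$ is tangent to all the $K_i$, so none is tangent to $M$ for small $\epsilon$. Hence the Killing fields give all of $\mathcal K$.
\end{proof}

\section{Minimal hypersurfaces on $\Sph^4$ with prescribed summands}
In this section, we insert a nondegenerate block $M$ into the sphere. Translate $M$ so that its heights satisfy $\sum h_i^*=0$. For $1\le i\le N$ put $b_i=h^*_i+\dots+h^*_N>0$, and let
\[
\Phi_{\rm odd}=\sum_{i\text{ odd}}b_i(a_i-a_{i-1}),\qquad\Phi_{\rm even}=\sum_{i\text{ even}}b_i(a_i-a_{i-1}).
\]

\begin{thm}\label{close}
Suppose that $\Phi_{\rm odd}$, $\Phi_{\rm even}$ and their sum are nonzero. Then there is an integer $D$ such that, for all large $m$, a stabilization of $\#^{4Dm^2}\overline M$ embeds minimally in $\Sph^4$. The areas tend to $(N+1)|\Sph^3|$ as $m\to\infty$.
\end{thm}

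For the blocks of Theorem \ref{block}, we have $\Phi_{\rm odd}=(2+o(1))b_1a_1$ and $\Phi_{\rm even}=-(1+o(1))b_2a_1$, while $b_1/b_2\to N/(N-1)$. So the hypothesis holds for small $\epsilon$. Thus Theorem \ref{close} implies Theorem \ref{main}, and with it Theorem \ref{summand}.

\subsection{Symmetries and graphs over the equator}
We work in the sphere of radius $m$, and parametrize its equator by
\[
m\Big(\cos\big(\tfrac\pi4+\tfrac{x_3}m\big)e^{i(x_1+x_2)/m},\ \sin\big(\tfrac\pi4+\tfrac{x_3}m\big)e^{i(x_1-x_2)/m}\Big).
\]
The metric is $dx^2-2\sin(2x_3/m)\,dx_1dx_2$. Put $\xi=x_2+ix_3$. Let $\Gamma$ be generated by the translations $x_1\mapsto x_1+\pi/D$ and $x_2\mapsto x_2+\pi$, and by the half-turn $\iota(x_1,\xi)=(x_1,-\xi)$. It is a group of orientation-preserving isometries of order $4Dm^2$. All our constructions are $\Gamma$-invariant.

As $m\to\infty$, the quotient by the translations converges to the flat cell $T^2\times\R$. In this cell, $\iota$ fixes two disjoint circles $\{\xi=0\}$ and $\{\xi=\pi/2\}$, which we call the \emph{axes}. Let $\mathsf G$ be an even Green's function of the cell, with $\Delta\mathsf G=-4\pi\delta_0$ and linear growth. Fourier expansion in $x_1$ gives
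\begin{equation}\label{green}
\mathsf G=-\frac{2D}\pi\log|\sin\xi|+\text{const}+O(e^{-cD}),
\end{equation}
smoothly on compact sets of $\xi\notin\pi\mathbb Z$.

Let $\mathsf g$ solve $\mathsf g''-2\tan(2t)\mathsf g'+3\mathsf g=0$ and be regular at $t=\pi/4$. The function $\sin2t$ solves the same equation with $8$ in place of $3$. By Sturm comparison, $\mathsf g$ has no zero on $[0,\pi/4]$. We normalize $\mathsf g(0)=1$. Then $\mathsf g'(0)=3\int_0^{\pi/4}\mathsf g\cos2t\,dt>0$. Put $c_0=2\pi/(|T^2|\mathsf g'(0))$. Let $\mathcal M_m$ be the minimal graph operator over $\Sph^3(m)$, whose linearization at zero is $\Delta+3m^{-2}$.

\begin{lem}\label{outer}
Let $S$ be $\Gamma$-invariant, supported in $|x_3|\le C$, and $O(m^{-2})$ with its derivatives. Then $\mathcal M_m(W)=S$ has an invariant solution
\[
W=\frac{mc_0}{4\pi}\Big(\int_{T^2\times\R}S\Big)\mathsf g(|x_3|/m)+o(m^{-1}).
\]
On bounded sets, $W=\mathrm{const}-\frac1{4\pi}\mathsf G*S+o(m^{-2})$ smoothly. The expansions may be differentiated in $S$.
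\end{lem}
\begin{proof}
The group $\Gamma$ contains the antipodal map of the equator. So $\Delta+3m^{-2}$ is invertible on invariant functions, with norm $O(m^2)$ in H\"older spaces.

Consider first the linear equation. The average of the solution over the tori $\{x_3=\text{const}\}$ is even and solves an ODE. Outside the support of $S$ it is a multiple of $\mathsf g(|x_3|/m)$, and integrating the ODE across the support determines the multiple. The remainder has zero average on tori of bounded diameter. By the Poincar\'e inequality it is $O(m^{-2})$ and decays exponentially in $|x_3|$. After multiplication by $m^2$, it converges to the decaying solution on the cell. This gives both expansions for the linear equation.

Since $W=O(m^{-1})$ and its derivatives are $O(m^{-2})$, the nonlinear terms of $\mathcal M_m(W)$ are $O(m^{-6})$. The contraction principle removes them by a correction of size $O(m^{-4})$.
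\end{proof}

\subsection{The limiting configuration}
In the cell we place two copies of $M$, exchanged by $\iota$. We also place $k_i$ catenoids between sheets $i-1$ and $i$. They lie on the axis $\xi=0$ if $i$ is odd, and on the axis $\xi=\pi/2$ if $i$ is even.

Let $\mathbf e_0,\dots,\mathbf e_N$ be the standard basis of $\R^{N+1}$. Given heights $h$, put $v_i=h_i-h_{i-1}$ and $q(v)=v^2/(4I^2)$. Each piece $P$ has a flux vector $a^P(h)$. It is $a(h)$ for a copy of $M$, and $q(v_i)(\mathbf e_i-\mathbf e_{i-1})$ for a catenoid of level $i$. For a large number $n$, let $k_i$ be the integer nearest to $nb_i/(c_0q(v_i^*))$. We choose $D$ large, then $n$ large, and let $m\to\infty$ last.

The heights will be determined by the equation
\begin{equation}\label{vert}
h=\frac{c_0}n\sum_Pa^P(h).
\end{equation}
As $n\to\infty$ it tends to $h=\sum_ib_i(v_i/v_i^*)^2(\mathbf e_i-\mathbf e_{i-1})$, which $h^*$ solves. The linearization there is $1-2\mathsf B$, where
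\[
\mathsf By=\sum_i\frac{b_i}{v_i^*}(y_i-y_{i-1})(\mathbf e_i-\mathbf e_{i-1}).
\]
The vector $h^*$ is increasing and $\mathsf Bh^*=h^*$. As in Lemma \ref{add}, the Perron--Frobenius theorem shows that the spectrum of $\mathsf B$ lies in $\{0\}\cup[1,\infty)$. So for large $n$, \eqref{vert} has a nondegenerate solution near $h^*$.

With this $h$, and with $x_P$ denoting the position of $P$, put
\[
\mathcal E=\sum_{\{P,P'\}}\langle a^P,a^{P'}\rangle\,\mathsf G(x_P-x_{P'}),
\]
where pairs with $\langle a^P,a^{P'}\rangle=0$ are omitted. One variable of $\mathcal E$ is the coordinate $\xi$ of the first copy of $M$. Let $\varpi$ denote the others: the coordinate $x_1$ and the frame of that copy, and the positions of the catenoids along the axes.

By \eqref{green}, the part of $\mathcal E$ which depends on $\xi$ is, after an affine normalization, as close as we like in $C^2_{loc}(d\xi)$ to
\[
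\Phi_{\rm odd}\log|\sin\xi|+\Phi_{\rm even}\log|\cos\xi|,
\]
uniformly in $\varpi$. This harmonic function has a critical point off the axes, where $\tan^2\xi=\Phi_{\rm odd}/\Phi_{\rm even}$. It is the real part of a holomorphic function whose second derivative there is $-2(\Phi_{\rm odd}+\Phi_{\rm even})\ne0$. So $\partial_\xi\mathcal E=0$ has a nondegenerate solution $\xi(\varpi)$ nearby, for every $\varpi$.

Catenoids of consecutive levels lie on different axes. Those whose levels differ by at least two do not interact. When two catenoids of the same level approach each other, $\mathcal E\to+\infty$. Hence $\mathcal E(\xi(\varpi),\varpi)$ is proper and bounded below.

Fix a compact sublevel set strictly above the minimum, and let $\mathcal Z$ be its product with a small closed disk of values of $\xi$. Any function whose differential is sufficiently $C^1$-close to $d\mathcal E$ on $\mathcal Z$ has an interior critical point. Indeed, we first solve for $\xi$ and then minimize over $\varpi$.

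\subsection{Proof of Theorem \ref{close}}
Put $\sigma=1/(nm)$. Given a point of $\mathcal Z$, apply Proposition \ref{point} over a small ball about each $x_P$, with parameters $h^P$ and $R^P$, where $R^P(0)=0$. We take the balls so small that those meeting a common sheet are disjoint. Define sources $S_i$ as in Step 2 of Section 6, with $\mathcal M_m$ in place of $\mathcal M$. Let $W_i$ be given by Lemma \ref{outer}. We have $\int S_i=4\pi\sigma^2(\sum_Pa_i^P+o(1))$.

We require $W_i=u_i$ on the boundary of each ball. Divide the mean value of this equation by $\sigma$, and the rest by $\sigma^2$. In the limit $m\to\infty$, the first part says that the $h^P$ are the relevant components of one solution of \eqref{vert}. The second part says that $R^P$ is, up to a constant, the regular part at $x_P$ of $-\sum_{P'}a^{P'}\mathsf G(\cdot-x_{P'})$.

This system has an invertible linearization. So for large $m$ we obtain a smooth family of closed $\Gamma$-invariant hypersurfaces $\Sigma$, parametrized by $\mathcal Z$. Their mean curvature vanishes except in the pieces, where it is $\sigma^{-1}\chi\mathsf J_P$. For a catenoid, $\mathsf J_P$ is $\iota$-invariant, so it is induced by translation along the axis.

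Since $W_i=\sigma(h_i\mathsf g(|x_3|/m)+o(1))$, the sheets are disjoint. A catenoid of level $i$ stays within $o(\sigma)$ of the slab between heights $\sigma h_{i-1}$ and $\sigma h_i$. So $\Sigma$ is embedded. It is glued along $2$-spheres from punctured copies of $S^3$ and $4Dm^2$ punctured copies of $\overline M$, which $\Gamma$ permutes preserving orientation. Hence it is a stabilization of $\#^{4Dm^2}\overline M$. Its area is $(N+1+o(1))|\Sph^3(m)|$.

It remains to make all the $\mathsf J_P$ vanish. Let $\mathcal A$ be the area of $\Sigma$ per cell, as a function on $\mathcal Z$, and put $|\mathsf J|=\sum_P|\mathsf J_P|$. A bounded tangent vector $\mathsf v$ of $\mathcal Z$ moves the ball of $P$ by a Killing field $X_P$. It changes the rescaled piece only at the rate $o(1)$, by Proposition \ref{point}(1) and because the limit of $h^P$ is constant on $\mathcal Z$. Hence
\begin{equation}\label{dA}
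d\mathcal A(\mathsf v)=\sum_P\int H\langle\nu,X_P\rangle+o(\sigma^3)|\mathsf J|.
\end{equation}

If $|\mathsf J|\ne0$, we can choose a bounded $\mathsf v$ such that $\langle\nu,X_P\rangle/\sigma$ is close to $\mathsf J_P/|\mathsf J|$ on the support of $\chi$, for every $P$. This uses the nondegeneracy of the pieces, with translations of size $O(\sigma)$ and rotations of size $O(1)$. For this choice, the sum in \eqref{dA} is at least $c\sigma^3|\mathsf J|$. This has two consequences.

First, at every critical point of $\mathcal A$ all the $\mathsf J_P$ vanish, so $\Sigma$ is minimal.

Second, Proposition \ref{point}(3) gives $|\mathsf J|=O(\sigma)$ on $\mathcal Z$. Differentiating that formula gives the same bound for the derivatives of $\mathsf J_P$ along $\mathcal Z$. So the error in \eqref{dA} is $o(\sigma^4)$ in $C^1$. Substituting the limit of $R^P$ into Proposition \ref{point}(3), we obtain
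\[
\sigma^{-4}d\mathcal A\to-4\pi\,d\mathcal E\qquad\text{in }C^1(\mathcal Z).
\]
By the choice of $\mathcal Z$, the function $\mathcal A$ has a critical point for all large $m$. This completes the proof. \qed

\appendix
\section{The potential of a curve}
In this section, we prove the expansion used in Section 5, in the notation of Section \ref{setting}.

\begin{lem}\label{pot}
Let $p\in\mathcal U$, let $\beta\in\Pi_3H^2_w$ be bounded, and let $P$ be the potential of $\frac12\beta\,d\ell|_\gamma$. Let $x=\rho e(\theta)$, where $\rho$ is small and has small argument. Then
\[
P(\gamma+x)=-\beta(1+\tfrac12\kappa\cdot x)\log\rho+N_0+N_1\cdot x+E,
\]
where $\|N_0\|_{H^2_w}+\|N_1\|_{H^1_w}\le C\log\Lambda$. The remainder $E$, and each of its derivatives by $\partial_s$, $\rho\partial_\rho$ and $\partial_\theta$, is $O(\Lambda^C|\rho^2\log\rho|)$ on the strip of width $w$. On the strip of width $w/2$, the factor $\Lambda^C$ can be omitted.
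\end{lem}
\begin{proof}
Put $\mathsf d=\gamma(s+r)-\gamma(s)$. Then
\[
P(\gamma(s)+x)=\frac12\int_{-\pi}^\pi\frac{(\alpha\beta)(s+r)\,dr}{(\mathsf d\cdot\mathsf d+\rho^2-2x\cdot\mathsf d)^{1/2}}.
\]
For small $w$ and $\delta$, the expression under the root stays in a narrow sector, and its modulus is comparable to $r^2+|\rho|^2$. So the following computations hold for complex as well as real values.

In terms of the arclength $\ell$ from $\gamma(s)$, that expression is $\rho^2+\ell^2(1-\kappa\cdot x)+O(|\ell|^4+|\rho||\ell|^3)$. The integrand with respect to $d\ell$ is therefore
\[
\frac{\beta+\ell\,\partial_\ell\beta}{(\rho^2+\ell^2)^{1/2}}+\frac{\beta\,\ell^2\,\kappa\cdot x}{2(\rho^2+\ell^2)^{3/2}}
\]
plus a remainder whose $j$-th derivatives in $x$ are $O((|\ell|+|\rho|)^{1-j})$. The displayed terms integrate to the logarithmic terms of the lemma, an affine function of $x$, and $O(\rho^2)$. The remainder integrates to an affine function of $x$ plus $O(\rho^2\log\rho)$.

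The constants involve finitely many derivatives of $\gamma$ and $\beta$. These are $O(\Lambda^C)$ on the strip of width $w$, since $g$ and $\beta$ have frequencies at most $\Lambda^3$. They are bounded on the strip of width $w/2$.

To estimate $N_0$ and $N_1$, take $\rho=\Lambda^{-C'}$, with $C'$ so large that $E/\rho$ is bounded in $H^2_w$. The functions $\mathsf d/r$ and $e(\theta)$ are bounded in the algebra $H^2_w$. So the integrand has norm $O((r^2+\rho^2)^{-1/2})$ in $H^2_w$, and $P(\gamma\pm x)=O(\log\Lambda)$ in that space. Averaging over the two signs bounds $N_0$.

Since $x\cdot\gamma'=0$, the function $x\cdot\mathsf d$ has norm $O(\rho r^2)$ in $H^1_w$. Hence
\[
\|P(\gamma+x)-P(\gamma-x)\|_{H^1_w}\le C\int_{-\pi}^{\pi}\frac{\rho r^2\,dr}{(r^2+\rho^2)^{3/2}}\le C\rho\log\Lambda,
\]
which bounds $N_1$.
\end{proof}

\end{document}
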